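\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\zp}{{\bf Z}_p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Cl}{Cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Prescribed unramified pro-$p$ Galois groups over $\zp$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime. We show that every finitely generated abelian pro-$p$ group is the Galois group of the maximal unramified pro-$p$ extension of some $\zp$-extension of a number field. The same holds for every finitely generated pro-$p$ group with finite commutator subgroup. For $p = 2$, the $\zp$-extension can be taken to be cyclotomic. These results extend Ozaki's realization theorems for finite $p$-groups and finite Iwasawa modules to groups and modules of arbitrary $\zp$-rank.
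\end{abstract}

\section{Introduction}

Fix a prime $p$. For an algebraic extension $L$ of $\Q$, let $M_L$ be the largest pro-$p$ extension of $L$ in which no place ramifies. Set $\mf{G}_L = \Gal(M_L/L)$, and let $X_L$ be its abelianization. Each class of fields $L$ gives rise to two inverse problems.

\begin{enumerate}
\item[1.] Which groups, or Galois modules, occur as $X_L$?
\item[2.] Which pro-$p$ groups occur as $\mf{G}_L$?
\end{enumerate}

For number fields, Yahagi \cite{yahagi} showed that $X_L$ can be any finite abelian $p$-group, and Ozaki \cite{ozaki-tower} showed that $\mf{G}_L$ can be any finite $p$-group. Effective versions of the latter theorem are given in \cite{hmr,kim}. Ozaki also realized every countably generated pro-$p$ group over a field of infinite degree built for the purpose.

The fields of infinite degree that matter in Iwasawa theory are the $\zp$-extensions $K$ of number fields $F$. Here $X_K$ is a finitely generated torsion module over $\Lambda = \zp[[\Gal(K/F)]] \cong \zp[[T]]$. Ozaki \cite{ozaki-module} took up the first problem for these fields and realized every finite $\Lambda$-module. The problem of prescribing the $\lambda$-invariant alone was studied in \cite{foo}.

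The group $\mf{G}_K$ is the main object of non-abelian Iwasawa theory \cite{ozaki-nonab}. The infinite finitely generated groups known to occur as $\mf{G}_K$ come from special families of fields. Okano \cite{okano} for odd $p$, and Mizusawa and Ozaki \cite{mo} for $p = 2$, determined when $\mf{G}_K$ is abelian for the cyclotomic $\zp$-extension of an imaginary quadratic field, and Mizusawa \cite{mizusawa} found metabelian examples. Sharifi \cite{sharifi} gave a criterion in terms of cup products for $K = \Q(\mu_{p^{\infty}})$, from which he deduced that $\mf{G}_K$ is abelian when $p < 1000$. See \cite{okano-triv} for related results on CM fields. In all the unconditional abelian examples that we know of, the $\zp$-rank is at most $3$. Thus the second problem has been open even for the groups $\zp^n$. We solve it for all finitely generated abelian groups, and for a larger class.

\begin{theorem} \label{main}
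Let $G$ be a finitely generated pro-$p$ group with finite commutator subgroup. Then there is a $\zp$-extension $K$ of a number field such that $\mf{G}_K \cong G$. If $p = 2$, then $K$ may be taken to be a cyclotomic $\Z_2$-extension.
\end{theorem}

We can also prescribe the larger group $\Pi_{K/F} = \Gal(M_K/F)$. Theorem \ref{main} is the case $\Pi = G \times \zp$ of the following.

\begin{theorem} \label{general}
Let $\Pi$ be a finitely generated pro-$p$ group with finite commutator subgroup, and let $G$ be a closed normal subgroup with $\Pi/G \cong \zp$. Then there are a number field $F$, a $\zp$-extension $K/F$, and an isomorphism $\Pi_{K/F} \cong \Pi$ that carries $\mf{G}_K$ onto $G$. If $p = 2$, then $K/F$ may be taken to be cyclotomic.
\end{theorem}

Taking $\Pi = X \rtimes \zp$, whose commutator subgroup is $TX$, we obtain a result on the first problem.

\begin{corollary}
Let $X$ be a finitely generated $\Lambda$-module such that $TX$ is finite. Then there is a $\zp$-extension $K/F$, cyclotomic if $p = 2$, such that $\mf{G}_K$ is abelian and $X_K \cong X$ as $\Lambda$-modules for a suitable generator of $\Gal(K/F)$.
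\end{corollary}

For odd $p$, the extensions that we construct are not cyclotomic, and we leave the cyclotomic case open.

The relations in our groups are found at the primes above $p$. The decomposition group of such a prime in $\Pi_{K/F}$ is abelian, so it provides a commuting pair of elements. We construct fields that have many primes above $p$ and in which these pairs are placed as we wish. After some preparation in Section \ref{prelim}, we realize the groups $\zp^d$ in Sections \ref{odd} and \ref{even}. In Section \ref{finite}, we pass to their extensions by finite groups.

\section{Characters and commutators} \label{prelim}

From now on, all number fields are totally imaginary, primes are finite, and generation of groups is topological. By a character of a field, we mean a continuous homomorphism from its absolute Galois group to $\F_p$. We write $\chi_v$ for the restriction of a character $\chi$ of $F$ to $F_v$, and we view it also as a character of $F_v^{\times}$ by local class field theory. The reciprocity law says that $\sum_v \chi_v(a) = 0$ for $a \in F^{\times}$. We often use the fact that inertia groups at primes not above $p$ are procyclic in pro-$p$ extensions.

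Let $K/F$ be a $\zp$-extension. The extension $M_K/F$ is ramified at the same primes as $K/F$. These lie above $p$, so $\Pi_{K/F}$ is finitely generated. For such a prime $v$, fix an embedding of algebraic closures. Let $D_v$ be the Galois group over $F_v$ of the compositum of $KF_v$ and the unramified $\zp$-extension of $F_v$. Then $D_v \cong \zp^2$, and we choose a basis $\gamma_v, \phi_v$ such that $\gamma_v$ generates the inertia subgroup. Since $M_K/K$ is unramified, the map from the absolute Galois group of $F_v$ to $\Pi_{K/F}$ factors through $D_v$. We call the image $(g_v,f_v)$ of $(\gamma_v,\phi_v)$ the \emph{type} of $v$. Its image $(\bar{g}_v,\bar{f}_v)$ in the Frattini quotient of $\Pi_{K/F}$ is the \emph{reduced type}.

\begin{lemma} \label{abelian}
Let $W$ be the Frattini quotient of $\Pi = \Pi_{K/F}$. If the elements $\bar{g}_v \wedge \bar{f}_v$ span $\bigwedge^2 W$, then $\Pi$ is abelian. If, in addition, $\Pi^{\rm ab}$ has $\zp$-rank at least $d = \dim W$, then $\Pi \cong \zp^d$.
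\end{lemma}

\begin{proof}
Set $\Pi_2 = [\Pi,\Pi]$. The commutator induces a surjection
$$
{\textstyle\bigwedge^2} W \to \Pi_2/\Pi_2^p[\Pi_2,\Pi],
$$
which kills $\bar{g}_v \wedge \bar{f}_v$ because $g_v$ and $f_v$ commute. The target is therefore trivial, and so is $\Pi_2$, as $\Pi$ is pro-$p$. The second statement follows at once.
\end{proof}

Dually, the hypothesis says that the cup products of pairs of distinct elements of a basis of $H^1(\Pi,\F_p)$ are linearly independent in $\bigoplus_v H^2(D_v,\F_p)$. The principle of proving commutativity in this way is not new. Compare \cite[Theorem 5.2]{sharifi}, where the cup products are global, and the central class field theory in \cite{okano,okano-triv}.

The next lemma is a standard result of the type of the Gras--Munnier theorem \cite{gm}. We include the proof, since we need it for $p = 2$ as well.

\begin{lemma} \label{oneprime}
Let $S$ be a finite set of primes of $F$ containing those above $p$, and let $\psi_v$ be a character of $F_v$ for each $v \in S$. There are a prime $w \notin S$ and a character $\chi$ of $F$ such that $\chi_v = \psi_v$ for $v \in S$, and such that $\chi$ is ramified at $w$ and at no other prime outside $S$. If $\mu_p \not\subset F$, then we may also prescribe the Frobenius element of $w$ in any given finite abelian $p$-extension of $F$.
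\end{lemma}

\begin{proof}
Let $B$ be the finite group of $a \in F^{\times}/F^{\times p}$ with $p \mid v(a)$ for all $v \notin S$, and set $\ell(a) = \sum_{v \in S} \psi_v(a)$. For $E = F(\mu_p,B^{1/p})$, Kummer theory gives $\Gal(E/F(\mu_p)) \cong \Hom(B,\mu_p)$. Fix a generator $\zeta$ of $\mu_p$. By the Chebotarev density theorem, some $w \notin S$ has $a \mapsto \zeta^{-\ell(a)}$ as a Frobenius element in $\Gal(E/F)$. Then $\mu_p \subset F_w$, and the $p$th power residue symbol gives a nonzero character $\psi_w$ of the unit group $U_w$ such that $\psi_w(a) = -\ell(a)$ for $a \in B$. Here we regard $a$ as an element of $U_w/U_w^p$.

Let $J$ be the idele group, and let $J_S$ be the open subgroup of ideles that are units outside $S$. The character $\psi_w + \sum_{v \in S} \psi_v$ of $J_S$ vanishes on $J_S \cap F^{\times}J^p$, since an element $aj^p$ of this intersection has $a \in B$. It therefore defines a character of an open subgroup of $J/F^{\times}J^p$. Any extension of it to this group of exponent $p$ gives the desired $\chi$.

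If $\mu_p \not\subset F$, then $\Gal(F(\mu_p)/F)$ acts on $\Hom(B,\mu_p)$ by nontrivial scalars. Hence $E$ is linearly disjoint from every abelian $p$-extension of $F$, which proves the last statement.
\end{proof}

Finally, we need a way to show that a cyclic extension has no characters of a given kind other than those from the base field.

\begin{lemma} \label{descent}
Let $\chi$ be a character of $F$ that is ramified at some prime not above $p$, and let $F'$ be the field that it cuts out. Let $H'$ be a $\Gal(F'/F)$-stable group of characters of $F'$ that are unramified outside $p$.
\begin{enumerate}
\item[a.] Every invariant element of $H'$ is the restriction of a character of $F$.
\item[b.] Suppose that some element of $H'$ is not invariant. Then a subgroup of $H'$ of order $p^2$ cuts out a nonabelian Galois extension $E/F$ of degree $p^3$. The character group of $\Gal(E/F)$ has a basis $\chi, x$, where $x$ restricts to an element of $H'$. The characters $\chi_v$ and $x_v$ are linearly dependent at every prime $v$ with abelian decomposition group in $E/F$, and in particular at every $v \nmid p$ that ramifies in $F'$.
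\end{enumerate}
\end{lemma}

\begin{proof}
An invariant element $y$ cuts out a field $F''$ that is abelian over $F$. If $w \nmid p$ ramifies in $F'$, then its inertia group in $\Gal(F''/F)$ is a complement to $\Gal(F''/F')$. Hence $y$ extends to a character of $F$, proving part a.

Let $\sigma$ generate $\Gal(F'/F)$. Since $\sigma-1$ is nilpotent on $H'$, the hypothesis of part b gives $z \in H'$ such that $y = (\sigma-1)z$ is nonzero and invariant. Let $E$ be cut out by $y$ and $z$, and let $x$ extend $y$. Then $\Gal(E/F)$ is nonabelian of order $p^3$, so its Frattini quotient is dual to the span of $\chi$ and $x$. A subgroup on which these two characters are independent is the whole group, and so is not abelian. If $v \nmid p$ ramifies in $F'$, then its inertia group in $E/F$ has order $p$. It is thus central in the decomposition group, with cyclic quotient, and the decomposition group is abelian.
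\end{proof}

When $\Pi_{K/F}$ is abelian, let us call a set $R$ of primes that ramify in $K$ a \emph{spanning set} if the $g_v$ with $v \in R$ generate $\Pi_{K/F}$ and the $f_v$ with $v \in R$ are $p$th powers. The next two sections are devoted to the following result.

\begin{theorem} \label{free}
Let $d, m \ge 1$. There is a $\zp$-extension $K/F$, cyclotomic if $p = 2$, such that $\Pi_{K/F} \cong \zp^d$ and such that, for suitable bases of the groups $D_v$, there are $m$ disjoint spanning sets.
\end{theorem}

\section{Free abelian groups for odd $p$} \label{odd}

In this section, $p$ is odd. Let $F$ be a field of degree $2r$ in which $p$ splits completely, and let $P$ be its set of primes above $p$. For $\Sigma \subseteq P$, let $H_{\Sigma}(F)$ be the group of characters of $F$ that are unramified outside $\Sigma$. Let $B_F$ be the group of $a \in F^{\times}/F^{\times p}$ with $p \mid v(a)$ for all $v$, and let $V_F$ be the subgroup of those that are $p$th powers at every $v \in P$. Class field theory gives an exact sequence
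$$
0 \to V_F \to B_F \to \prod_{v \in P} U_v/U_v^p \to \Hom(H_P(F),\F_p) \to \Cl_F/p \to 0.
$$
Since $\dim B_F = r-1+\dim \Cl_F/p$ and the product has dimension $2r$, we have
\begin{equation} \label{dimension}
\dim H_P(F) = r+1+\dim V_F.
\end{equation}

The following proposition produces characters with given local behavior and shows that there are no others. The assertion $V_{F'} = 0$ is a case of the going-up theorem for $p$-rational fields \cite{gj,movahhedi}.

\begin{proposition} \label{genus}
Suppose that $V_F = 0$, and let $\Sigma \subseteq P$ satisfy $H_{\Sigma}(F) = 0$. Let $0 \le d \le r$, and choose characters $\psi_{i,v}$ of $F_v = \Q_p$ for $1 \le i \le d$ and $v \in \Sigma$. There is a cyclic extension $F'/F$ of degree $p$ with the following properties.
\begin{enumerate}
\item[a.] The prime $p$ splits completely in $F'$, and $V_{F'} = 0$.
\item[b.] If $\Sigma'$ is the set of primes above $\Sigma$, then $H_{\Sigma'}(F')$ has a basis $x_1,\ldots,x_d$ such that $x_i$ restricts to $\psi_{i,v}$ at each prime above each $v \in \Sigma$.
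\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{oneprime}, we may successively choose characters $\chi_1,\ldots,\chi_d$ of $F$ and primes $w_1,\ldots,w_d \notin P$ as follows. The character $\chi_i$ restricts to $\psi_{i,v}$ at $v \in \Sigma$, is trivial at the other primes of $P$ and at $w_1,\ldots,w_{i-1}$, and is ramified outside $P$ exactly at $w_i$. We then choose a character $\chi$ that is trivial at all primes of $P$, is such that $(\chi-\chi_i)_{w_i}$ is unramified and nonzero for each $i$, and is ramified at exactly one further prime $w_0$. Since $\dim H_P(F) \ge d+1$, we can arrange at the same time that $\Fr_{w_0},\ldots,\Fr_{w_d}$ are linearly independent functionals on $H_P(F)$. Let $F'$ be cut out by $\chi$. Then $p$ splits completely in $F'$.

If $V_{F'} \neq 0$, then it has a nonzero element fixed by $\Gal(F'/F)$. As $\mu_p \not\subset F'$, the inflation-restriction sequence shows that this element is represented by some $a \in F^{\times}$. Then $a$ is a $p$th power at the primes of $P$, and $p \mid v(a)$ for $v$ other than the $w_i$. The reciprocity law gives
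$$
\sum_{i=0}^d w_i(a)\, x(\Fr_{w_i}) = 0
$$
for all $x \in H_P(F)$. Hence $p \mid w_i(a)$ for all $i$, and $a$ lies in $V_F = 0$. This contradiction proves part a.

Set $H' = H_{\Sigma'}(F')$. A character of $F$ restricts to an element of $H'$ if and only if it is unramified outside $\Sigma \cup \{w_0,\ldots,w_d\}$. By subtracting a multiple of $\chi$ and then multiples of the $\chi_i$, we can move such a character into $H_{\Sigma}(F) = 0$. The group of these characters thus has basis $\chi,\chi_1,\ldots,\chi_d$. By Lemma \ref{descent}a, the restrictions $x_i$ of the $\chi_i$ form a basis of the invariants of $H'$.

Suppose that $H'$ has an element that is not invariant. By Lemma \ref{descent}b, there is a nonzero $x = \sum_{j=1}^d a_j\chi_j$ such that $x$ and $\chi$ are dependent at every $w_i$. Let $i$ be least with $a_i \neq 0$. Since $\chi_j$ is trivial at $w_i$ for $j > i$, we have $x_{w_i} = a_i(\chi_i)_{w_i}$. But $(\chi_i)_{w_i}$ is ramified and differs from $\chi_{w_i}$ by a nonzero unramified character, so the two are independent. This contradiction proves part b.
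\end{proof}

To obtain $\zp^d$ from these characters, we allow ramification at just enough further primes above $p$.

\begin{proof}[Proof of Theorem \ref{free} for odd $p$]
The prime $p$ splits in $\Q(\sqrt{1-4p})$. A reduced quadratic form of the discriminant of this field has first coefficient $a < 2\sqrt{p/3}$, and there are at most $a$ such forms for each $a$. The class number is therefore less than $2p/3 + \sqrt{p/3} \le p$. In particular, the groups $H_{\varnothing}$ and $V$ vanish for this field.

We apply Proposition \ref{genus} repeatedly with $\Sigma = \varnothing$ and $d = 0$. This gives a field $F_1$ of degree $2r_1$ in which $p$ splits completely, with $H_{\varnothing}(F_1) = 0$ and $V_{F_1} = 0$, and with
$$
r_1 - 1 \ge \binom{d}{2} + md.
$$
Restriction to inertia at a prime above $p$ defines, up to a scalar, a functional on the group of characters of $F_1$ unramified outside $p$. These $2r_1$ functionals span the dual space, since $H_{\varnothing}(F_1) = 0$. By \eqref{dimension}, some $r_1+1$ of them form a basis. The set $\Sigma$ of the remaining $r_1-1$ primes satisfies $H_{\Sigma}(F_1) = 0$.

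For each pair $i < j$, select a prime $v \in \Sigma$, and let $\psi_{i,v},\psi_{j,v}$ be a basis of the two-dimensional space of characters of $\Q_p$. For each $i$, select $m$ primes $v \in \Sigma$, and let $\psi_{i,v}$ be ramified. We take all the selected primes to be distinct and all other $\psi_{k,v}$ to be zero. Let $F$, $\Sigma'$, and $x_1,\ldots,x_d$ be the field, set, and characters given by Proposition \ref{genus}. Define $r$ and $P$ for $F$ as before.

Let $A$ be the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $p$. It has $\zp$-rank at least $r+1$ by class field theory, and it has $r+1$ generators by \eqref{dimension}. Hence $A \cong \zp^{r+1}$. For $v \in P$, let $\iota_v$ generate the inertia group at $v$ in $A$. Since $\dim H_{\Sigma'}(F) = d$, the $\iota_v$ with $v \notin \Sigma'$ span a subspace of codimension $d$ in $A/p$. Choose $R \subseteq P - \Sigma'$ so that the $\iota_v$ with $v \in R$ give a basis of this subspace. Then
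$$
H_{P-R}(F) = H_{\Sigma'}(F) \quad \text{and} \quad A/\langle \iota_v \mid v \in R \rangle \cong \zp^d.
$$
Let $M/F$ be the extension corresponding to this quotient.

Choose a surjection $\Gal(M/F) \to \zp$ that is nonzero on each of the finitely many nonzero images of the $\iota_v$, and let $K$ be the resulting $\zp$-extension. The inertia groups of $M/F$ inject into $\Gal(K/F)$, so $M \subseteq M_K$. Moreover, $M_K/F$ is unramified outside $P-R$. It follows that $x_1,\ldots,x_d$ is a basis of the character group of $\Pi_{K/F}$. Let $e_1,\ldots,e_d$ be the dual basis of its Frattini quotient.

Every prime above a selected prime is ramified in $M$, and hence in $K$. Above the prime selected for $i < j$, the element $\bar{g}_v \wedge \bar{f}_v$ is a nonzero multiple of $e_i \wedge e_j$. Lemma \ref{abelian} now gives $\Pi_{K/F} \cong \zp^d$. Above a prime selected for $i$ alone, $\bar{g}_v$ spans $\F_pe_i$ and $\bar{f}_v \in \F_pe_i$. After multiplying $\phi_v$ by a power of $\gamma_v$, we have $\bar{f}_v = 0$. These primes provide $m$ disjoint spanning sets.
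\end{proof}

\section{Free abelian groups over cyclotomic $\Z_2$-extensions} \label{even}

In this section, $p = 2$, the prime $2$ is unramified in $F$, and $K/F$ is cyclotomic. Every prime above $2$ then ramifies in $K$, so we cannot vary the set of ramified primes. We vary their number instead.

Let $2r$ be the degree of $F$, let $s$ be the number of its primes above $2$, and set $n(F) = s-r$. Let $H(F)$ be the character group of $\Pi_{K/F}$, and let $W(F)$ be its Frattini quotient. A character of $F$ lies in $H(F)$ if and only if it is unramified outside $2$ and factors through $D_v$ at each $v \mid 2$. By class field theory, the subgroup of $\Pi_{K/F}^{\rm ab}$ generated by inertia is the quotient of $\Z_2^s$ by the closure of the image of the global units. Hence
\begin{equation} \label{rank}
\operatorname{rank}_{\Z_2} \Pi_{K/F}^{\rm ab} \ge n(F)+1.
\end{equation}

We record two local facts. First, the four characters of $D_v$ correspond under Kummer theory to $1$, $u$, $2$, and $2u$, where $u$ is a unit such that $F_v(\sqrt{u})$ is the unramified quadratic extension. Thus a character of $D_v$ is ramified exactly when its Kummer generator has odd valuation. As $F_v(\sqrt{-1})/F_v$ is ramified, we see that $\sqrt{-1} \notin M_K$.

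Second, $D_v$ is torsion-free, so its characters vanish on $-1 \in F_v^{\times}$. At an odd prime, a ramified character is nonzero on $-1$ exactly when the prime has norm $3$ modulo $4$. The reciprocity law therefore gives the following parity rule: a character of $F$ that factors through $D_v$ at every $v \mid 2$ is ramified at an even number of primes of norm $3$ modulo $4$.

\begin{lemma} \label{quadratic}
Suppose that $\dim W(F) = n+1$. Let $I$ be a set of primes above $2$ such that the $\bar{g}_v$ with $v \in I$ are linearly independent. Consider the following two cases.
\begin{enumerate}
\item[a.] We have $|I| = n$.
\item[b.] We have $|I| = n-1$, and we are given a character $\psi$ of $F$ that factors through $D_v$ at every $v \mid 2$ and is ramified at exactly one odd prime $w_1$. Moreover, $\Fr_{w_1} \in W(F)$ is not in the span of the $\bar{g}_v$ with $v \in I$.
\end{enumerate}
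In either case, there is a quadratic extension $F'/F$ in which the primes of $I$ are inert and the other primes above $2$ split, and for which restriction gives an isomorphism $H(F) \cong H(F')$ in case a and $H(F) \oplus \F_2\psi \cong H(F')$ in case b.
\end{lemma}

\begin{proof}
We treat case b. For case a, delete every mention of $\psi$ and $w_1$.

Since $\sqrt{-1} \notin M_K$, there is a prime $w$ of norm $3$ modulo $4$ such that $\Fr_w$, $\Fr_{w_1}$, and the $\bar{g}_v$ with $v \in I$ form a basis of $W(F)$. By Lemma \ref{oneprime}, there is a character $\chi$ that is ramified exactly at $w$, $w_1$, and one further odd prime $w'$, and that is nontrivial at a prime $v \mid 2$ exactly when $v \in I$. By the parity rule, $w_1$ has norm $1$ modulo $4$ and $w'$ has norm $3$ modulo $4$. Let $F'$ be cut out by $\chi$, and set $K' = KF'$.

The extension $M_{K'}/K$ is unramified above $2$, so the decomposition groups at $v \mid 2$ in $\Gal(M_{K'}/F)$ are quotients of $D_v$. A character of $F$ therefore restricts to an element of $H(F')$ if and only if it factors through $D_v$ at every $v \mid 2$ and is unramified at all odd primes other than $w$, $w'$, and $w_1$. By adding multiples of $\chi$ and $\psi$, we can make such a character unramified at $w$ and $w_1$. The parity rule then puts it in $H(F)$. The group of these characters is thus $H(F) \oplus \F_2\psi \oplus \F_2\chi$. By Lemma \ref{descent}a, restriction identifies $H(F) \oplus \F_2\psi$ with the invariants of $H(F')$.

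Suppose that $H(F')$ has an element that is not invariant, and take $E$ and $x$ as in Lemma \ref{descent}b. The group $\Gal(E/F)$ is nonabelian of order $8$ and contains the four-group $\Gal(E/F')$, so it is dihedral. The two involutions outside this subgroup are conjugate. Each inertia group at $w$, $w'$, or $w_1$ is generated by one of them. After adding $\chi$ if necessary, we may thus assume that $x$ is unramified at these primes, so that $x$ is a nonzero element of $H(F)$.

Now $x$ and $\chi$ are locally dependent at $w$, at $w_1$, and at the primes of $I$. At $w$ and $w_1$, the character $\chi$ is ramified and $x$ is not, so $x(\Fr_w) = x(\Fr_{w_1}) = 0$. At $v \in I$, the character $\chi_v$ is nonzero and unramified, so $x(\bar{g}_v) = 0$. Hence $x$ vanishes on a basis of $W(F)$, a contradiction.
\end{proof}

Let us describe the reduced types over $F'$. We use the basis $\gamma_v,\phi_v$ at the primes above a split prime $v$, and the basis $\gamma_v,\phi_v^2$ above an inert one. In case a, we have $W(F') = W(F)$. A split prime gives two primes of its own reduced type, and $v \in I$ gives one prime of reduced type $(\bar{g}_v,0)$. In case b, we have $W(F') = W(F) \oplus \F_2e$, where $e$ is dual to $\psi$. A split prime gives two primes of reduced type
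\begin{equation} \label{newtype}
(\bar{g}_v + \psi(\gamma_v)e,\ \bar{f}_v + \psi(\phi_v)e).
\end{equation}

If $n(F) = n$, then in both cases
$$
n(F') = 2n-|I| = \dim W(F') - 1.
$$
By \eqref{rank} and Lemma \ref{abelian}, the group $\Pi_{K'/F'}$ is then free abelian of rank $n(F')+1$, provided that the wedge products of the reduced types span $\bigwedge^2 W(F')$. We use this without further comment.

Let us say that $F$ is \emph{$n$-adapted} if $n(F) = n$, if $\Pi_{K/F} \cong \Z_2^{n+1}$, and if there is a set $\mc{T} \subseteq W(F) \times W(F)$ such that
\begin{enumerate}
\item[i.] each element of $\mc{T}$ is the reduced type of at least two primes,
\item[ii.] the $g \wedge f$ with $(g,f) \in \mc{T}$ span $\bigwedge^2 W(F)$, and
\item[iii.] there is a basis $g_0,\ldots,g_n$ of $W(F)$ with $(g_i,0) \in \mc{T}$ for all $i$.
\end{enumerate}
For such a field, we may apply case a of Lemma \ref{quadratic} with $I$ consisting of one prime of each of the reduced types $(g_1,0),\ldots,(g_n,0)$. A reduced type that occurs $k$ times for $F$ occurs at least $2k-1$ times for $F'$, and $F'$ is again $n$-adapted. By repeating this, we can make every element of $\mc{T}$ occur as often as we wish. In view of iii, Theorem \ref{free} for $p = 2$ is thus a consequence of the following.

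\begin{proposition}
For every $n \ge 0$, there is an $n$-adapted field.
\end{proposition}

\begin{proof}
For $n = 0$, start with $F = \Q(\sqrt{-3})$. It has class number $1$ and one prime above $2$, so $\Pi_{K/F}$ is generated by $g_v$ and is isomorphic to $\Z_2$. Choose $\phi_v$ so that $\bar{f}_v = 0$. Case a of Lemma \ref{quadratic} with $I = \varnothing$ gives a $0$-adapted field.

For $n = 1$, start with $F = \Q(\sqrt{-7})$, for which $n(F) = 1$. Let $\alpha \in F$ be a root of $X^2-X+2$. The characters unramified outside $2$ correspond to the group generated by $-1$, $2$, and $\alpha$ modulo squares. The unit root of $X^2-X+2$ in $\Z_2$ is $3$ modulo $8$. Up to squares, $-\alpha$ therefore equals $5$ at one prime above $2$ and $10$ at the other. It follows that $H(F)$ has a basis corresponding to $2$ and $-\alpha$, and that it restricts isomorphically to the character group of $D_v$ at both primes. The two reduced types $(g_0,f_0)$ and $(g_1,f_1)$ thus satisfy $g_i \wedge f_i \neq 0$. Also $g_0 \neq g_1$, since $F(\sqrt{-\alpha})$ is ramified at just one of the primes.

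We apply case a three times. The first time, $I$ consists of the prime of reduced type $(g_0,f_0)$. The next two times, it consists of one prime of reduced type $(g_1,f_1)$. The numbers of primes of the reduced types $(g_0,0)$, $(g_1,0)$, and $(g_1,f_1)$ become, in turn,
$$
(1,0,2), \qquad (2,1,2), \qquad (4,3,2).
$$
The last field is $1$-adapted.

Now suppose that $F$ is $n$-adapted with $n \ge 1$. We may assume that every element of $\mc{T}$ occurs at least five times. For $0 \le i \le n-1$, choose a prime $v_i$ of reduced type $(g_i,0)$, and set $I = \{v_1,\ldots,v_{n-1}\}$. For each element of $\mc{T}$, choose four further primes of that reduced type. Assign to them characters $\psi_v$ of $D_v$ in such a way that $(\psi_v(\gamma_v),\psi_v(\phi_v))$ takes all four values. Set $\psi_v = 0$ at every other prime above $2$ except $v_0$.

Let $x \in H(F)$ satisfy $x(g_0) = 1$ and $x(g_i) = 0$ for $i \ge 1$, and let $a \in F^{\times}$ be a Kummer generator for $x$. Since $x$ is ramified at $v_0$, the valuation of $a$ there is odd. We may therefore choose an unramified character $\psi_{v_0}$ such that $\sum_{v \mid 2} \psi_v(a) = 1$. Lemma \ref{oneprime} gives a character $\psi$ with these restrictions that is ramified at exactly one odd prime $w_1$. As $a$ has even valuation at all odd primes, the reciprocity law gives $\psi_{w_1}(a) = 1$. Thus $a$ is not a square at $w_1$, which means that $x(\Fr_{w_1}) = 1$. In particular, $\Fr_{w_1}$ is not in the span of $g_1,\ldots,g_{n-1}$.

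Let $F'$ be given by case b of Lemma \ref{quadratic}, and let $\mc{T}'$ be the inverse image of $\mc{T}$ in $W(F') \times W(F')$. By \eqref{newtype}, every element of $\mc{T}'$ occurs at least twice. The set $\mc{T}'$ contains $\mc{T}$ and all the pairs $(g_i,e)$, which gives ii. It also contains $(g_0+e,0)$, which gives iii. Hence $F'$ is $(n+1)$-adapted.
\end{proof}

We remark that this argument depends on the fact that $-1$ acts trivially on $\Z_2$ modulo $2$. For odd $p$, an automorphism of $\zp^d$ of order $p$ is never trivial modulo $p$, and the new characters in a step that raises the rank could not all come from the base field.

\section{Extensions by finite groups} \label{finite}

We now let $p$ be arbitrary, and we enlarge $\Pi_{K/F}$ by one central extension at a time. Following Ozaki \cite{ozaki-tower} and Hajir, Maire, and Ramakrishna \cite{hmr}, we solve an embedding problem with one new ramified prime and absorb its ramification in a cyclic extension ramified at two primes. Those authors use the units of the top field of a finite tower to show that nothing further appears. Our tower is infinite, and we use the groups $D_v$ for this purpose.

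\begin{proposition} \label{step}
Let $K/F$ be a $\zp$-extension, let $\Sigma$ be its set of ramified primes, and let $(g_v,f_v)$ be the type of $v \in \Sigma$. Let $\Pi' \to \Pi_{K/F}$ be a surjection of pro-$p$ groups with kernel $C$ of order $1$ or $p$, and let $Z$ be the center of $\Pi'$. Suppose given lifts $g'_v \in \Pi'$ of $g_v$ and $f'_v \in Z$ of $f_v$ for all $v \in \Sigma$. Suppose also that there are disjoint subsets $\Sigma_0, \Sigma_1$ of $\Sigma$ such that, for each $i$, the $g'_v$ with $v \in \Sigma_i$ generate $\Pi'$ and the $f'_v$ with $v \in \Sigma_i$ lie in $Z^p$.

Then there is a cyclic extension $F'/F$ of degree $p$, not contained in $M_K$, with the following properties. For $K' = KF'$, there is an isomorphism $\Pi_{K'/F'} \cong \Pi'$ compatible with the maps to $\Pi_{K/F}$. Every $v \in \Sigma$ is inert in $F'$, and the prime above it has type $(g'_v,(f'_v)^p)$.
\end{proposition}

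\begin{proof}
We give the proof for $C$ of order $p$, with generator $c$. If $C$ is trivial, take $c = 1$, let $\rho$ below be the natural map, and delete every mention of $w_1$.

Let $G_F$ be the absolute Galois group of $F$. For $v \in \Sigma$, define $\rho_v \colon D_v \to \Pi'$ by
$$
\rho_v(\gamma_v) = g'_v, \qquad
\rho_v(\phi_v) = \begin{cases} f'_vc & \text{if } v \in \Sigma_1, \\ f'_v & \text{otherwise.} \end{cases}
$$
This lifts the restriction at $v$ of $G_F \to \Pi_{K/F}$. At every other prime, that map is unramified and has an unramified lift. The obstruction in $H^2(G_F,C)$ to a global lift is thus locally trivial. Since $H^2(G_F,C)$ injects into the Brauer group of $F(\mu_p)$, the obstruction vanishes.

A global lift $\rho_0$ is ramified at only finitely many primes. Indeed, outside $\Sigma$ it maps inertia into $C$, and $C$ injects into a finite quotient of $\Pi'$. Two local lifts differ by a character with values in $C$. By Lemma \ref{oneprime}, we may therefore twist $\rho_0$ to obtain a lift $\rho$ that restricts to $\rho_v$ at each $v \in \Sigma$ and is ramified at exactly one prime $w_1$ outside $\Sigma$, with $w_1 \nmid p$. By the same lemma, there is a character $\chi$ with $\chi(\phi_v) = 1$ for all $v \in \Sigma$ that is ramified exactly at $w_1$ and one further prime $w_2 \nmid p$.

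Let $t$ generate a group of order $p$, and consider
$$
\rho\, t^{\chi} \colon G_F \to Q = \Pi' \times \langle t \rangle.
$$
The images of inertia at $w_1$ and $w_2$ are generated by $ct^a$ and $t$, respectively, for some $a \in \F_p^{\times}$. Their direct product is the kernel $V = C \times \langle t \rangle$ of $Q \to \Pi_{K/F}$. Hence $\rho\, t^{\chi}$ is surjective. Let $M'$ be the field that it cuts out, and let $F'$ be cut out by $\chi$, so that $\Gal(M'/F') = \Pi'$. The extension $M'/K$ is unramified above $\Sigma$, since the local maps there factor through $D_v$. The inertia groups at $w_1$ and $w_2$ meet $\Pi'$ trivially, and no other prime ramifies. Thus $M' \subseteq M_{K'}$.

We claim that $M' = M_{K'}$. If not, then since $M_{K'}/F$ is a pro-$p$ Galois extension, it contains a Galois extension $M''/F$ of degree $p$ over $M'$. The group $\tilde{Q} = \Gal(M''/F)$ is a central extension of $Q$ by a group of order $p$. For $y$ in the center of $Q$ and $q \in Q$, let $\{y,q\} \in \Gal(M''/M')$ be the commutator of any lifts of $y$ and $q$. This pairing is continuous and bimultiplicative, so it is trivial when $y \in Z^p$.

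The extension $M''/K$ is unramified above $\Sigma$. The decomposition group of $v \in \Sigma$ in $\tilde{Q}$ is therefore a quotient of $D_v$, and so is abelian. It follows that
$$
\{t,g'_v\} = \{f'_vt,g'_v\} = 1 \quad (v \in \Sigma_0), \qquad
\{ct,g'_v\} = \{f'_vct,g'_v\} = 1 \quad (v \in \Sigma_1).
$$
Each of $t$ and $ct$ thus pairs trivially with $\Pi'$. Each also pairs trivially with itself and generates $Q$ together with $\Pi'$. Hence the inverse image of $V$ is central in $\tilde{Q}$.

Since $M''/M'$ is unramified, the inertia groups at $w_1$ and $w_2$ in $\tilde{Q}$ have order $p$. They lie in the inverse image of $V$, so they are central and do not depend on the choice of primes above $w_1$ and $w_2$. They generate a subgroup that maps isomorphically onto $V$. Its fixed field has degree $p$ over $M_K$ and is everywhere unramified over $K$. This contradicts the definition of $M_K$ and proves the claim.

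Finally, $v \in \Sigma$ is inert in $F'$, and we may use the basis $\gamma_v,\phi_v^p$ at the prime above it. As $c^p = 1$, its type is as stated.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem \ref{general}]
Let $N$ be the inverse image in $\Pi$ of the torsion subgroup of $\Pi^{\rm ab}$. Then $N$ is a finite normal subgroup contained in $G$, and $\Pi/N \cong \zp^d$ for some $d \ge 1$. Every element of $\Pi$ has finitely many conjugates, so its centralizer is open. As $\Pi$ is finitely generated, its center $Z$ is open as well. Choose $e$ such that every $p^e$th power in $\Pi/N$ lies in the image of $Z^p$.

Take $K/F$ as in Theorem \ref{free} with $m = 2|N|+2$. Identify $\Pi_{K/F}$ with $\Pi/N$ in such a way that $\mf{G}_K$ corresponds to $G/N$. Divide the spanning sets into two collections of $|N|+1$ sets, with unions $\Sigma_0$ and $\Sigma_1$. We apply Proposition \ref{step} $e$ times with $C$ trivial. This preserves the group, the set of ramified primes, and the $g_v$, and it raises each $f_v$ to the power $p^e$. We may therefore assume that every $f_v$ has a lift $\tilde{f}_v \in Z^p$.

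Next, we choose lifts $\tilde{g}_v \in \Pi$ of the $g_v$. For each $i$, lift the $g_v$ arbitrarily on one of the spanning sets in $\Sigma_i$. These lifts generate a subgroup $\Pi_i$ with $\Pi_iN = \Pi$. For each $\nu \in N$, take a further prime $v \in \Sigma_i$, and choose $\tilde{g}_v$ in the coset $\Pi_i\nu$. Choose the remaining lifts arbitrarily. Then the $\tilde{g}_v$ with $v \in \Sigma_i$ generate $\Pi$.

Let $N = N_0 \supset N_1 \supset \cdots \supset N_k = 1$ be a chain of normal subgroups of $\Pi$ with successive quotients of order $p$. Suppose, for some $j < k$, that $\Pi_{K/F}$ has been identified with $\Pi/N_j$, that $\mf{G}_K$ corresponds to $G/N_j$, and that the type of each ramified prime is the image of $(\tilde{g}_v,\tilde{f}_v^{\,p^j})$. This holds for $j = 0$. The images of these pairs in $\Pi' = \Pi/N_{j+1}$ satisfy the hypotheses of Proposition \ref{step}. The resulting extension $K'/F'$ has the same properties with $j+1$ in place of $j$, since $\mf{G}_{K'}$ is the inverse image of $\mf{G}_K$. After $k$ steps, we obtain the desired $\zp$-extension. Each step replaces $K$ by its compositum with a number field, so for $p = 2$ it remains cyclotomic.
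\end{proof}

\end{document}
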